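\documentclass[11pt]{article}
\usepackage{theorem,amsmath,amssymb}
\theoremstyle{change}
\theorembodyfont{\itshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\demobox}{\vrule height6pt width6pt depth0pt}
\newenvironment{demo}[1][Proof.]{\noindent{\it #1}}
{{\unskip\nobreak\hfil\qquad\demobox\parfillskip=0pt\par}\medskip}

\newcommand{\tens}{\otimes}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sset}{\subseteq}
\newcommand{\rig}{\mathit{rig}}
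\newcommand{\crys}{\mathit{crys}}
\newcommand{\Fet}{\mathrm{Fet}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\RHom}{R\mathrm{Hom}}

\begin{document}

\title{\bf Integral models of rigid cohomology\\ with tame descent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $k$ be a perfect field of characteristic $p>0$, $W$ its ring of
Witt vectors and $K=W[1/p]$. For which finite \'etale covers $Y$ of a
$k$-variety $X$ can the rigid cohomology of $Y$ be computed,
compatibly with Galois descent, by a perfect complex of $W$-modules?
The question is a part of Grothendieck's request
\cite[\S1.7]{Grothendieck} for a finitely generated integral $p$-adic
cohomology of arbitrary varieties. Abe and Crew \cite{AC} made it
precise with their notion of a \textit{globally perfect model}. They
proved that there is no such model when $X$ is a smooth affine curve
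and all covers are allowed. Their obstruction comes from a wildly
ramified cover, so one asks whether wild ramification is the only
obstruction.

The positive results in the literature concern constant coefficients,
and their finiteness statements rest on resolution of singularities.
Under strong resolution hypotheses Ertl, Shiho and Sprang \cite{ESS}
constructed a finitely generated theory, and Merici \cite{Merici}
showed that it has tame descent. Annala, Hoyois and Iwasa \cite{AHI}
and Merici, R\"ulling and Saito \cite{MRS} define integral theories
without these hypotheses, but the finite generation of these theories
is obtained from good compactifications. Perry and Schreieder
\cite{PS} have recently sketched a proof of resolution when $p$ is
large compared to the dimension, and they report an anonymous formal
proof for all $p$. We use neither. In any case resolution does not
settle the question for cohomology with coefficients, since an
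overconvergent $F$-isocrystal may have wild monodromy and then has no
logarithmic extension to any compactification.

The main result of this paper, theorem \ref{thm:main}, is an existence
theorem. For \textit{every} variety $X$, which may be open and
singular, and \textit{every} overconvergent $F$-isocrystal $\cE$ on
$X$, the functor $Y\mapsto H^\cdot_\rig(Y,\cE)$ has a globally perfect
model on the category of all tame covers of $X$. If $X$ is smooth the
same holds with compact supports. Together with the argument of Abe
and Crew this gives a criterion, theorem \ref{thm:iff}: a Galois
category of covers admits globally perfect models after every base
change if and only if it consists of tame covers.

The starting point is familiar. One resolves $X$ by a hypercover made
of alterations and takes log crystalline cohomology, as in
\cite{Tsuzuki} and \cite{ESS}. The resulting complex is finitely
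generated in each degree, but it is usually not perfect: wild
alterations create torsion in infinitely many degrees. Truncating it
destroys descent. We truncate instead a complex of sheaves on a
compactification, and this works for two reasons. First, the truncated
complex is still coherent modulo $p$ (theorem \ref{thm:truncation}).
Second, on the quotient of a normal crossings pair by an arbitrary
finite group, all tame covers at once have inertia groups of order
prime to $p$ (proposition \ref{prop:adapted}). On such a space
truncation commutes with descent.

We should say what is not proven here. Our models depend on auxiliary
choices, and so in general does their torsion. They satisfy the axioms
of \cite{AC} on the tame covers of a given $X$, but we do not obtain a
single theory that is functorial for all morphisms of varieties. In
particular we do not prove that the theories of \cite{AHI} and
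\cite{MRS} are finitely generated.

\section{Truncation and Perfect Models}
\label{sec:models}

In what follows a variety is a reduced separated $k$-scheme of finite
type. Diagrams and limits in derived categories are taken in the
$\infty$-categorical sense, and $C/p^n$ is the cone of $p^n$ on a
complex $C$.

Let $X$ be a connected variety and $\Fet(X)$ the category of its
finite \'etale covers. A \textit{Galois subcategory} $\cC\sset\Fet(X)$
is the full subcategory of covers on whose fiber $\pi_1(X)$ acts
through a given profinite quotient $\Pi$. With surjections as
coverings it defines a topos $X_\cC$, the topos of discrete
$\Pi$-sets. For $\cC=\Fet(X)$ the next definition is that of
\cite[\S2]{AC}.

\begin{defn}
  An object $M$ of $D^+(X_\cC,W)$ is \emph{globally perfect} if the
  complexes $R\Gamma(Y,M)$, for $Y$ in $\cC$, are perfect with
  Tor-amplitude in an interval independent of $Y$. It is a
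  \emph{globally perfect model} of a functor $H^\cdot$ from $\cC$ to
  graded $K$-vector spaces if moreover
  $H^\cdot(Y,M)\tens_WK\simeq H^\cdot(Y)$ functorially in $Y$.
\end{defn}

We will construct such objects from presheaves.

\begin{lemma}\label{lemma:presheaf}
  Let $C$ be a contravariant functor from $\cC$ to $D^{\ge a}(W)$
  taking disjoint unions to products. Suppose that for every connected
  Galois cover $Y'\to X$ in $\cC$ and every subgroup $H$ of its group,
  $C(Y'/H)\to R\Gamma(H,C(Y'))$ is an isomorphism. Then the
  sheafification $M$ of $C$ satisfies $R\Gamma(Y,M)\simeq C(Y)$ for
  all $Y$.
\end{lemma}
\begin{demo}
  We may take $Y$ connected. As a complex of discrete $\Pi$-modules
  $M$ is the direct limit of the $C(Y')$, which are uniformly bounded
  below. Hence $R\Gamma(Y,M)$ is the direct limit of the
  $R\Gamma(\Gal(Y'/Y),C(Y'))$, each of which is $C(Y)$.
\end{demo}

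The first assertion of the following proposition is proven in
\cite{AC} for affine $X$, by a different method.

\begin{prop}\label{prop:dual}
  Let $M$ be globally perfect. If $Y'\to Y$ is a Galois cover in $\cC$
  with group $H$, then $R\Gamma(Y',M)$ is a perfect complex of
  $W[H]$-modules. Furthermore there is a globally perfect $M^\vee$
  with $R\Gamma(Y,M^\vee)\simeq\RHom_W(R\Gamma(Y,M),W)$, compatibly
  with the automorphisms of $Y$.
\end{prop}
\begin{demo}
  Put $N=R\Gamma(Y',M)$ and let $P\sset H$ be a Sylow $p$-subgroup.
  Since $N$ is a retract of the complex induced from its restriction
  to $P$, it suffices to show that $N$ is perfect over $W[P]$. The
  ring $k[P]$ is local and self-injective, and
  \[
    \RHom_{k[P]}(k,N/p)\simeq R\Gamma(Y'/P,M)/p
  \]
  is bounded with finite-dimensional cohomology. So the minimal
  injective resolution of $N/p$ is a bounded complex of finite free
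  $k[P]$-modules. It follows that the minimal free resolution of $N$
  over the local ring $W[P]$ is bounded.

  Represent $M$ by a complex of injectives. The transfer maps make
  $R\Gamma(Y,M)$ covariant in $Y$, so its $W$-dual is
  contravariant. Since $N$ is perfect over $W[H]$, the transfer
  identifies $W\tens^L_{W[H]}N$ with $R\Gamma(H,N)$. Dualizing, we get
  the hypothesis of lemma \ref{lemma:presheaf}, which produces
  $M^\vee$.
\end{demo}

We now turn to truncation. The next definition records the properties
of a direct image of crystalline cohomology that we need. We write
$\sigma$ for the Frobenius of $W$.

\begin{defn}
  Let $T$ be a proper $k$-scheme. An object $\cK$ of $D(T_\et,W)$ is
  \emph{coherent} if it is derived $p$-complete, $\cK/p$ lies in
  $D^{\ge0}$, and for every $n\ge2$ the following holds. The sheaves
  $\cH^i(\cK/p^a)$ for $a\le n$ can be given structures of coherent
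  $W_n\cO_T$-modules, compatible with their $W$-module structures up
  to a power of $\sigma$, for which the Bockstein maps
  $\cH^i(\cK/p)\to\cH^{i+1}(\cK/p^{n-1})$ are linear.
\end{defn}

Such a $\cK$ lies in $D^{\ge0}$. It need not be bounded, and the
sheaves $\cH^i(\cK)/p$ need not be coherent.

\begin{thm}\label{thm:truncation}
  Let $\cK$ be coherent and $m\ge0$. Suppose that $T$ has a finite
  cover by affine opens $V$ such that $H^i(V,\cK)\tens_WK=0$ for all
  $i>m$. Then $R\Gamma(T,\tau_{\le m}\cK)$ is a perfect complex of
  $W$-modules with Tor-amplitude in $[0,m+\dim T]$, and its map to
  $R\Gamma(T,\cK)$ becomes an isomorphism after tensoring with $K$.
\end{thm}

The proof depends on a uniform bound for the torsion.

\begin{lemma}\label{lemma:bounded}
  With these hypotheses, each sheaf $\cH^i(\cK)$ with $i>m$ is killed
  by a power of $p$.
\end{lemma}
\begin{demo}
  For $V$ in the given cover, the modules $H^i(V,\cK)$ and
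  $H^{i+1}(V,\cK)$ are derived $p$-complete and torsion. By Bhatt's
  theorem \cite{Bhatt} any such module is killed by a power of $p$.
  Choose $p^N$ with $N\ge1$ killing all of them and put $n=2N+1$. Then
  $p^{2N}$ kills $H^i(V,\cK/p^n)$.

  The cohomology sheaves of $\cK/p^n$ are coherent, so
  \[
    H^i(V',\cK/p^n)=\Gamma(V',\cH^i(\cK/p^n))
  \]
  for every affine $V'$ \'etale over $T$. Taking $V'=V$ we see that
  $p^{2N}$ kills the sheaf $\cH^i(\cK/p^n)$, and hence it kills these
  groups for all $V'$. Now put $H=H^i(V',\cK)$. Since $H/p^nH$ embeds
  in $H^i(V',\cK/p^n)$ we have $p^{2N}H=p^{2N+1}H$. The module
  $p^{2N}H$ is thus $p$-divisible. It is also derived $p$-complete,
  being the image of an endomorphism of $H$, and so it is zero.
\end{demo}

\begin{demo}[Proof of theorem \ref{thm:truncation}.]
  Put $\cT=\tau_{\le m}\cK$. The sheaf $\cH^i(\cT/p)$ equals
  $\cH^i(\cK/p)$ for $i<m$ and vanishes for $i>m$, while
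  \[
    \cH^m(\cT/p)=\ker\bigl(\cH^m(\cK/p)\to\cH^{m+1}(\cK)\bigr).
  \]
  By the lemma $\cH^{m+1}(\cK)$ is killed by some $p^N$, and it then
  injects into $\cH^{m+1}(\cK/p^N)$. Thus $\cH^m(\cT/p)$ is the kernel
  of a Bockstein map, and is a coherent $W_{N+1}\cO_T$-module. As $T$
  is proper and $k$ is perfect, $R\Gamma(T,\cT)/p$ has
  finite-dimensional cohomology concentrated in degrees
  $[0,m+\dim T]$.

  By the lemma again, each cohomology group of
  $R\Gamma(T,\tau_{>m}\cK)$ is killed by a power of $p$. This gives
  the last assertion of the theorem. It also shows that
  $R\Gamma(T,\tau_{>m}\cK)$ is derived $p$-complete, and therefore so
  is $R\Gamma(T,\cT)$. A derived $p$-complete complex whose reduction
  is perfect is itself perfect, with the same amplitude.
\end{demo}

\section{Tame covers}
\label{sec:tame}

A finite \'etale cover $Y\to X$ is \textit{tame} if for every smooth
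curve $C$ over $k$ and every morphism $C\to X$, the cover
$Y\times_XC\to C$ is tamely ramified at infinity. This is the
curve-tameness of Kerz and Schmidt \cite{KS}. It is stable under base
change, and for connected $X$ the tame covers form a Galois
subcategory $\Fet^t(X)$.

If a finite group acts on a scheme or a field, the \textit{inertia
  group} $I(z)$ of a point or valuation $z$ is the subgroup fixing $z$
and acting trivially on its residue field. Kerz and Schmidt prove the
next lemma assuming the existence of regular models; Temkin's theorem
is enough for their argument.

\begin{lemma}\label{lemma:valuations}
  Let $Y\to U$ be a connected tame Galois cover of a smooth
  variety. The inertia group of any valuation of $k(Y)$ trivial on $k$
  has order prime to $p$.
\end{lemma}
\begin{demo}
  Suppose that $I(v)$ contains an element $h$ of order $p$. The cover
  $Y\to Y/\langle h\rangle$ is tame, so we may assume that the group
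  is $\bZ/p$. By \cite[Thm.\ 4.4]{KS} a tame cover of a smooth variety
  is tamely ramified at every divisorial valuation, which here means
  unramified. By \cite[Thm.\ 1.3.2]{Temkin} there is a finite purely
  inseparable extension $L$ of $k(U)$ with a smooth affine model $B$
  on which the valuation induced by $v$ has a center. Purely
  inseparable extensions do not change inertia groups. So the
  normalization of $B$ in $L\,k(Y)$ is unramified in codimension one,
  and is \'etale by purity. Then $I(v)$ is trivial, a contradiction.
\end{demo}

It does not follow that the inertia groups of points on a given
compactification have order prime to $p$. For example, a cone over an
ordinary elliptic curve has tame $\bZ/p^n$-covers ramified at the
vertex, for every $n$. We need compactifications on which this does
not happen for \textit{any} tame cover.

Let $X$ be a connected variety and fix a dense open immersion into a
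proper variety $\bar X$. For a scheme $T$ over $\bar X$ we write
$T^\circ=T\times_{\bar X}X$.

\begin{defn}
  A proper $\bar X$-scheme $T$ is \emph{adapted} if for every
  connected Galois cover $Y\to X$ in $\Fet^t(X)$, with group $G$,
  every geometric point of $T$ has an \'etale neighborhood $V$ such
  that the $G$-torsor $Y\times_XV^\circ$ is induced from a subgroup of
  order prime to $p$.
\end{defn}

Any proper scheme over an adapted scheme is adapted.

\begin{prop}\label{prop:adapted}
  Let $T\sset\bar X$ be an integral closed subscheme meeting
  $X$. There is an alteration $T'\to T$ such that $T'$ is adapted and
  $k(T')$ is purely inseparable over $k(T)$.
\end{prop}
\begin{demo}
  By de Jong \cite[5.13, 5.15]{dJ97} there is an alteration $Z\to T$
  with $Z$ smooth and projective, and a finite group $\Gamma$ acting
  faithfully on $Z$ over $T$, such that $Z\setminus Z^\circ$ lies in a
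  strict normal crossings divisor and $L=k(Z)^\Gamma$ is purely
  inseparable over $k(T)$. We claim that $T'=Z/\Gamma$ is adapted.

  Let $Y\to X$ be tame and Galois with group $G$. Its fiber over the
  generic point of $T'$ is given by a homomorphism $\rho$ from the
  absolute Galois group of $L$ to $G$. Let $N$ be the compositum of
  $k(Z)$ and the fixed field of $\ker\rho$, and let $\tilde Z$ be the
  normalization of $Z$ in $N$. We take inertia groups in $\Gal(N/L)$
  and in its quotient $\Gamma$. Since $T'$ is normal, the torsor over
  a strict localization of $T'$ reduces to $\rho(I(\tilde z))$, for
  $\tilde z$ any point of $\tilde Z$ above the given point. This
  reduction spreads out to an \'etale neighborhood. So it suffices to
  find above each $z\in Z$ a point $\tilde z$ such that
  $\rho(I(\tilde z))$ has order prime to $p$.

  Let $P$ be a Sylow $p$-subgroup of $I(z)$. We first construct a
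  valuation $v$ of $k(Z)$ centered at $z$ with $P\sset I(v)$. If $z$
  is the generic point we take the trivial valuation. Otherwise let
  $\fm$ be the maximal ideal of the regular local ring $\cO_{Z,z}$ and
  $\kappa$ its residue field. The $\fm$-adic order is a $P$-invariant
  valuation whose residue field is the function field of the
  projective space $\bP(\fm/\fm^2)$ over $\kappa$. The $p$-group $P$
  acts $\kappa$-linearly on $\fm/\fm^2$, so it preserves a complete
  flag of linear subspaces of this projective space. Let $v$ be the
  composite of the $\fm$-adic order with the valuation defined by the
  flag. It is $P$-invariant and has residue field $\kappa$, so
  $P\sset I(v)$.

  Extend $v$ to a valuation $\tilde v$ of $N$ and let $\tilde z$ be
  its center. The kernel of $I(\tilde z)\to I(z)$ is an inertia group
  of $\tilde Z\to Z$. This cover is \'etale over $Z^\circ$, and tamely
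  ramified along the normal crossings divisor by lemma
  \ref{lemma:valuations}. By Abhyankar's lemma the kernel therefore
  has order prime to $p$. On the other hand
  $I(\tilde v)\sset I(\tilde z)$ surjects onto $I(v)$, so its order is
  divisible by $|P|$. Hence $I(\tilde v)$ contains a Sylow
  $p$-subgroup of $I(\tilde z)$. By lemma \ref{lemma:valuations},
  applied over a smooth open subset of $T'^\circ$, the group
  $\rho(I(\tilde v))$ has order prime to $p$. So $\rho$ kills this
  Sylow subgroup, as required.
\end{demo}

Applying the proposition to one irreducible component at a time, we
find by noetherian induction closed subsets
$X=X_0\supset X_1\supset\dots\supset X_{r+1}=\emptyset$ and adapted
schemes $T_0,\dots,T_r$ such that $T_i^\circ\to X$ is bijective on
geometric points over $X_i\setminus X_{i+1}$. We fix these. For a
nonempty $S\sset\{0,\dots,r\}$ we let $T_S$ be the fiber product over
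$\bar X$ of the $T_i$ with $i\in S$. Every $T_S$ is adapted.

\section{The main theorem}
\label{sec:main}

\begin{thm}\label{thm:main}
  Let $X$ be a connected variety over a perfect field $k$ of
  characteristic $p>0$, and $\cE$ an overconvergent $F$-isocrystal on
  $X/K$. The functor $Y\mapsto H^\cdot_\rig(Y,\cE)$ on $\Fet^t(X)$ has
  a globally perfect model. If $X$ is smooth, so does
  $Y\mapsto H^\cdot_{\rig,c}(Y,\cE)$.
\end{thm}

We first recall the results on rigid cohomology that the proof uses. A
\textit{pair} $(U,V)$ is a separated $k$-scheme $V$ of finite type
with an open subscheme $U$. It is an \textit{nc pair} if $V$ is smooth
and proper and $V\setminus U$ is a strict normal crossings divisor.

\begin{itemize}
\item[(a)] Rigid cohomology $R\Gamma_\rig((U,V),\cE)$ is a
  contravariant functor from pairs over $(X,\bar X)$ to
  $D^{\ge0}(K)$. It equals $R\Gamma_\rig(U,\cE)$ when $V$ is proper,
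  satisfies Zariski descent in $U$, and is unchanged by a morphism
  $(U,V')\to(U,V)$ that is the identity on $U$ with $V'\to V$
  proper. If $V$ is closed in a smooth formal $W$-scheme, it is the
  cohomology of the overconvergent de Rham complex on the tube of
  $V$. See \cite{LS} and \cite{CT}.
\item[(b)] Let $V'\to V$ be proper and let $U'$ be the inverse image
  of $U$. If $U'\to U$ is surjective, then $R\Gamma_\rig(-,\cE)$
  satisfies descent for the \v{C}ech nerve of $(U',V')\to(U,V)$. This
  is Tsuzuki's theorem \cite{Tsuzuki}.
\item[(c)] An overconvergent $F$-isocrystal on a smooth variety
  extends, after an alteration, to a locally free convergent log
  isocrystal with nilpotent residues on an nc pair
  \cite[Thm.\ 2.4.4]{KedIV}. Restriction to the open part is fully
  faithful on such log isocrystals \cite[Thm.\ 6.4.5]{KedI}. In
  particular the extension is unique, inherits a Frobenius structure,
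  and commutes with pullback by morphisms of nc pairs.
\item[(d)] Let $V$ be a separated fs log scheme, log smooth and of
  finite type over $k$, with charts Zariski locally. Let $U$ be the
  locus where its log structure is trivial. A locally free convergent
  log $F$-isocrystal $\cF$ on $V$ determines up to isogeny a coherent
  crystal $F$ on $V/W$, and there is a functorial isomorphism
  $R\Gamma_\crys(V/W,F)\tens_WK\simeq R\Gamma_\rig((U,V),j^\dagger\cF)$.
  This is due to Shiho \cite[2.3.9, 2.4.4, 3.1.1]{Shiho}.
\end{itemize}

For $Y$ in $\Fet^t(X)$ let $\bar Y$ be the normalization of $\bar X$
in $Y$. For $V$ separated and of finite type over $\bar X$ put
\[
  R(Y,V)=R\Gamma_\rig\bigl((Y\times_{\bar X}V,\ \bar Y\times_{\bar X}V),\cE\bigr).
\]
Thus $R(Y,\bar X)=R\Gamma_\rig(Y,\cE)$.

\begin{lemma}\label{lemma:descent}
  Let $T$ be proper over $\bar X$, let $V\sset T$ be open, and let
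  $(T_\alpha)$ be a diagram of proper $T$-schemes. Suppose that for
  every geometric point $t$ of $T^\circ$, the sets $T_\alpha(t)$ of
  lifts of $t$ have contractible homotopy colimit. Then
  $R(Y,V)\simeq\lim_\alpha R(Y,T_\alpha\times_TV)$.
\end{lemma}
\begin{demo}
  Give the category of proper $T$-schemes the topology whose coverings
  are the finite families that are jointly surjective over
  $T^\circ$. Each $t$ defines a point $T'\mapsto T'(t)$ of this
  site. If a family of morphisms to $T'$ is surjective for all these
  points, then finitely many of its members meet all the generic
  points of $T'^\circ$, and by properness they form a covering. So
  these points are conservative, and the hypothesis says that the
  colimit of the $T_\alpha$ maps to $T$ by a local equivalence. By (b)
  the functor $T'\mapsto R(Y,T'\times_TV)$ is a sheaf. It takes values
  in $D^{\ge0}$, so it is hypercomplete and inverts local
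  equivalences.
\end{demo}

For a geometric point $t$ of $X$, the homotopy colimit of the sets
$T_S(t)$ is the join of the sets $T_i(t)$. One of the latter is a
point, so the join is contractible and
\begin{equation}\label{eq:cube}
  R\Gamma_\rig(Y,\cE)\simeq\lim_SR(Y,T_S).
\end{equation}

\begin{lemma}\label{lemma:vanishing}
  If $V$ is affine and embeds as a closed subscheme of $\bA^N_k$, then
  $R(Y,V)$ has no cohomology in degrees $>3N+3$, for every $Y$.
\end{lemma}
\begin{demo}
  The scheme $Y_V=Y\times_{\bar X}V$ is \'etale over $V$, so it has a
  basis of opens $U$ that admit an immersion into $\bA^1_V$ over
  $V$. By (a) the cohomology of $(U,\bar Y\times_{\bar X}V)$ is that of
  $(U,\bar U)$, where $\bar U$ is the closure of $U$ in $\bP^1_V$. It
  is computed on the tube of $\bar U$ in the formal completion of
  $\bA^N_W\times\bP^1_W$. This tube is an increasing admissible union
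  of a sequence of quasi-compact separated rigid spaces of dimension
  $\le N+1$. These have cohomological dimension $\le N+1$
  \cite[2.5.8]{dJvdP}, so the tube has cohomological dimension
  $\le N+2$. The de Rham complex has length $N+1$, so its cohomology
  vanishes in degrees $>2N+3$. We conclude by Zariski descent on the
  noetherian space $Y_V$, whose dimension is at most $N$.
\end{demo}

We next choose hypercovers of all the $T_S$ compatibly. Let $J$ be the
category of pairs $j=(S,n)$ with $S$ as above and $n\ge0$. An arrow
$(S',n')\to(S,n)$ is an inclusion $S'\sset S$ together with an
increasing injection $[n']\to[n]$. Call a proper $\bar X$-scheme $Z$
\textit{good} if $(Z^\circ,Z)$ is an nc pair on which the pullback of
$\cE$ extends as in (c).

\begin{lemma}\label{lemma:hypercover}
  There is a contravariant functor $j\mapsto Z_j$ from $J$ to good
  schemes, with compatible morphisms $Z_{S,n}\to T_S$, such that
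  \[
    R(Y,V)\simeq\lim_nR(Y,Z_{S,n}\times_{T_S}V)
  \]
  for every $Y$, every $S$ and every open $V\sset T_S$.
\end{lemma}
\begin{demo}
  By (c) and de Jong's theorem \cite[Thm.\ 4.1]{dJ96}, every proper
  $\bar X$-scheme $B$ receives a morphism from a good scheme $Z$ with
  $Z^\circ\to B^\circ$ surjective. We construct $Z_j$ by induction on
  $|S|+n$. Let $B_j$ be the limit, in the category of $T_S$-schemes,
  of the $Z_{S',n'}\times_{T_{S'}}T_S$ over the finitely many
  nonidentity arrows $(S',n')\to j$. Choose $Z_j\to B_j$ as above.

  Let $t$ be a geometric point of $T_S^\circ$. We claim that in the
  semisimplicial set $Z_{S,\cdot}(t)$ every boundary of an $n$-simplex
  can be filled. Such a boundary is a compatible family of points
  indexed by the arrows $(S',n')\to(S,n)$ with $n'<n$. We extend it to
  the arrows $(S',n)\to(S,n)$ by induction on $|S'|$. At each step the
  points already chosen define a point of $B_{S',n}^\circ$, and this
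  lifts to $Z_{S',n}$. The claim follows. So $Z_{S,\cdot}(t)$ is
  contractible and lemma \ref{lemma:descent} applies.
\end{demo}

Give $Z_j$ the log structure of its boundary and let $\cE_j$ be the
extension of $\cE$. Choose a coherent crystal $E_j$ on $Z_j/W$ in its
isogeny class whose values on local smooth lifts have no $p$-torsion.
Only finitely many arrows $i\to j$ end at $j$. Multiplying the lattices
$E_j$ successively by suitable negative powers of $p$, we can thus
assume that each transition map sends the pullback of $E_i$ into $E_j$.
These maps are compatible with composition, because the $E_j$ have no
$p$-torsion.

For $Y$ in $\Fet^t(X)$ let $Y_j$ be the normalization of $Z_j$ in
$Y\times_XZ_j^\circ$, with the log structure of its boundary. By
lemma \ref{lemma:valuations} and Abhyankar's lemma, $Y_j\to Z_j$ is a
finite Kummer \'etale cover \cite[Thm.\ 7.6]{Illusie}. In particular
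$Y_j$ is log smooth over $k$. It has charts Zariski locally, since its
characteristic sheaf embeds in the rationalization of the pullback of
that of $Z_j$. It is functorial in $Y$ and $j$.

Let $\mathfrak Z$ be a local smooth formal lift of $Z_j$ and its
boundary. The cover lifts uniquely to $\mathfrak Y\to\mathfrak Z$, and
the log crystalline cohomology of $Y_j$ with coefficients in $E_j$ is
locally computed by
\begin{equation}\label{eq:dR}
  E_j(\mathfrak Z)\tens_{\cO_{\mathfrak Z}}\cO_{\mathfrak Y}
  \tens_{\cO_{\mathfrak Z}}\Omega^\cdot_{\mathfrak Z}(\log)
\end{equation}
\cite[Thm.\ 6.4]{Kato}. Here $\cO_{\mathfrak Y}$ is locally free over
$\cO_{\mathfrak Z}$, because $W[Q]$ is free over $W[\bN^s]$ for a
saturated Kummer extension $Q$ of $\bN^s$. So the terms of
(\ref{eq:dR}) are coherent and have no $p$-torsion.

Define a complex $\cK_{Y,S}$ of \'etale sheaves on $T_S$ by
\[
  R\Gamma(V,\cK_{Y,S})=\lim_nR\Gamma_\crys\bigl(Y_{S,n}\times_{T_S}V/W,\,E_{S,n}\bigr).
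\]
All terms lie in $D^{\ge0}$, so this semicosimplicial limit commutes
with $\tens_WK$. By (a), (d) and lemma \ref{lemma:hypercover} we get
\begin{equation}\label{eq:rational}
  R\Gamma(V,\cK_{Y,S})\tens_WK\simeq R(Y,V)
\end{equation}
for every open $V\sset T_S$.

\begin{lemma}\label{lemma:coherent}
  The complex $\cK_{Y,S}$ is coherent.
\end{lemma}
\begin{demo}
  It is a limit of derived $p$-complete complexes, and
  $\cK_{Y,S}/p$ lies in $D^{\ge0}$ by (\ref{eq:dR}). The usual formula
  \[
    (a_0,\dots,a_{n-1})\mapsto\sum_ip^i\tilde a_i^{\,p^{n-i}},
  \]
  in which $\tilde a_i$ is any lift of $a_i$, defines a natural
  homomorphism from $W_n\cO$ to the crystalline structure sheaf over
  $W_n$. It restricts to $\sigma^n$ on $W_n$. Through it the
  $\cK_{Y,S}/p^a$ for $a\le n$, and the triangles relating them, become
  $W_n\cO_{T_S}$-linear.

  By induction on $a$ it suffices to check that the cohomology sheaves
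  are coherent when $a=1$. In that case the action is through the
  finite morphism $F^n$, and $\cK_{Y,S}/p$ is the total complex of the
  direct images of the reductions of (\ref{eq:dR}) along the proper
  morphisms $Y_{S,n'}\to T_S$. In each degree only finitely many
  coherent sheaves contribute.
\end{demo}

The next lemma is where we use that $T_S$ is adapted.

\begin{lemma}\label{lemma:acyclic}
  Let $Y'\to X$ be connected, tame and Galois with group $G$, let
  $H\sset G$ and put $Y=Y'/H$. For every $m$ the natural map
  \[
    \tau_{\le m}\cK_{Y,S}\to R\Gamma(H,\tau_{\le m}\cK_{Y',S})
  \]
  is an isomorphism.
\end{lemma}
\begin{demo}
  It suffices to show that
  $\cH^i(\cK_{Y,S})\to R\Gamma(H,\cH^i(\cK_{Y',S}))$ is an isomorphism
  for each $i$. This is local on $T_S$. So we may work over an \'etale
  $V\to T_S$ such that $Y'\times_XV^\circ$ is induced from a subgroup
  $I\sset G$ of order prime to $p$. Then $Y'\times_XV^\circ$ is a
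  disjoint union of pieces $Y'_c$ indexed by $c\in G/I$. These are
  permuted by $H$, and the stabilizer $H_c$ of each has order prime to
  $p$. Moreover $Y\times_XV^\circ$ is the disjoint union of the
  $Y'_c/H_c$, where $c$ runs through representatives of the
  $H$-orbits.

  Normalization commutes with \'etale base change, so these
  decompositions extend simultaneously to all the
  $Y'_{S,n}\times_{T_S}V$ and $Y_{S,n}\times_{T_S}V$. If $\cK_c$ is the
  summand belonging to $Y'_c$, we get
  \[
    \cH^i(\cK_{Y',S})|_V=\bigoplus_c\operatorname{Ind}_{H_c}^H\cH^i(\cK_c).
  \]
  By Shapiro's lemma, and since $|H_c|$ is invertible in $W$, applying
  $R\Gamma(H,-)$ gives $\bigoplus_c\cH^i(\cK_c)^{H_c}$ in degree
  zero. Finally the $H_c$-invariants of the complex (\ref{eq:dR}) for
  $Y'_c$ form the same complex for $Y'_c/H_c$. As taking invariants is
  exact, the last sum is $\cH^i(\cK_{Y,S})|_V$.
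\end{demo}

\begin{demo}[Proof of theorem \ref{thm:main}.]
  Choose a finite affine open cover of each of the finitely many
  $T_S$. By lemma \ref{lemma:vanishing} and (\ref{eq:rational}) there
  is an integer $m$, independent of $Y$, such that
  $H^i(V,\cK_{Y,S})\tens_WK=0$ for $i>m$ and all $V$ in these covers.

  For $S'\sset S$ with projection $f:T_S\to T_{S'}$ we have a map
  $f^{-1}\cK_{Y,S'}\to\cK_{Y,S}$. Since $f^{-1}$ is exact it induces a
  map on truncations. We can therefore define
  \[
    C(Y)=\lim_SR\Gamma(T_S,\tau_{\le m}\cK_{Y,S}),
  \]
  a contravariant functor of $Y$ that takes disjoint unions to
  products.

  Let $e$ be the largest of the $\dim T_S$. By lemma
  \ref{lemma:coherent} and theorem \ref{thm:truncation}, each term of
  the limit is perfect with amplitude in $[0,m+e]$. The limit is taken
  over the nonempty subsets of a set with $r+1$ elements, so $C(Y)$ is
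  perfect with amplitude in $[0,m+e+r]$. The last assertion of theorem
  \ref{thm:truncation}, together with (\ref{eq:rational}) and
  (\ref{eq:cube}), gives functorial isomorphisms
  \[
    C(Y)\tens_WK\simeq\lim_SR(Y,T_S)\simeq R\Gamma_\rig(Y,\cE).
  \]
  The functor $R\Gamma(H,-)$ commutes with $R\Gamma(T_S,-)$ and with
  limits, so lemma \ref{lemma:acyclic} shows that $C$ satisfies the
  hypothesis of lemma \ref{lemma:presheaf}. Its sheafification is the
  desired model.

  Suppose now that $X$ is smooth of dimension $d$. Let $M$ be a model
  for $H^\cdot_\rig(-,\cE^\vee)$ and let $M^\vee$ be as in proposition
  \ref{prop:dual}. If $Y\to X$ is Galois with group $G$, Poincar\'e
  duality \cite[Thm.\ 1.2.3]{KedFin} gives $G$-equivariant
  isomorphisms
  \[
    H^i(Y,M^\vee[-2d])\tens_WK\simeq H^i_{\rig,c}(Y,\cE).
  \]
  Both sides are sheaves on $\Fet^t(X)$ with finite-dimensional
  values. They thus correspond to discrete representations of a
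  profinite group over $K$, and these are semisimple. The displayed
  isomorphisms show that the two representations have the same
  multiplicities, so they are isomorphic. Hence $M^\vee[-2d]$ is a
  model for $H^\cdot_{\rig,c}(-,\cE)$.
\end{demo}

The theorem cannot be extended to any larger class of covers that is
stable under base change.

\begin{thm}\label{thm:iff}
  Let $X$ be a connected variety and $\cC\sset\Fet(X)$ a Galois
  subcategory. The following are equivalent.
  \begin{itemize}
  \item[\rm(i)] Every cover in $\cC$ is tame.
  \item[\rm(ii)] For every morphism of varieties $X'\to X$ and every
    overconvergent $F$-isocrystal $\cE$ on $X'$, the functor
    $Y\mapsto H^\cdot_\rig(Y\times_XX',\cE)$ on $\cC$ has a globally
    perfect model.
  \item[\rm(iii)] The same holds whenever $X'$ is a smooth affine
    curve and $\cE$ is constant of rank one.
  \end{itemize}
\end{thm}
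\begin{demo}
  Assume (i). We may suppose that $X'$ is connected, and then theorem
  \ref{thm:main} gives a model $M'$ on $\Fet^t(X')$. Applying lemma
  \ref{lemma:presheaf} to $Y\mapsto R\Gamma(Y\times_XX',M')$ we get
  (ii), which contains (iii).

  That (iii) implies (i) is the argument of \cite{AC}. Suppose that a
  Galois cover $Y\to X$ in $\cC$ becomes wildly ramified over a smooth
  affine curve $X'$, and put $Y'=Y\times_XX'$. Then some subgroup $P$
  of order $p$ has a fixed geometric point on the smooth
  compactification of $Y'$. By Riemann--Hurwitz
  \[
    \chi(Y')=p\,\chi(Y'/P)-(p-1)s,
  \]
  where $s>0$ is the sum of the Swan conductors of a nontrivial
  character of $P$. If $M$ were a model, $R\Gamma(Y,M)$ would be
  perfect over the local ring $W[P]$ by proposition
  \ref{prop:dual}. It would then be represented by a bounded complex
  of finite free modules, which forces $\chi(Y')=p\,\chi(Y'/P)$.
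\end{demo}

\section{Examples}
\label{sec:examples}

Suppose that $(X,\bar X)$ is an nc pair and that $\cE$ extends as in
(c), with a lattice $E$ as above. Then $\bar X$ is adapted by
Abhyankar's lemma, and we can take $r=0$, $T_0=\bar X$ and
$Z_j=\bar X$ for all $j$. The truncation has no effect, and the model
is the log crystalline cohomology of the Kummer \'etale covers of
$\bar X$, torsion included.

If $X$ is proper every cover is tame. Theorem \ref{thm:main} then
gives a globally perfect model on all of $\Fet(X)$, in exactly the
sense of \cite{AC}, for arbitrary singularities and arbitrary
coefficients.

The truncation is needed already for $X=\bA^1$. Let
$\pi:\bA^1\to\bA^1$ be the cover $x\mapsto x^p-x$, with group
$\Gamma=\bZ/p$, and let $\cE$ be the quotient of $\pi_*\cO^\dagger$ by
the constants. Its pullback by $\pi$ is constant, with the equivariant
lattice $L=W[\Gamma]/W$. The log crystalline cohomology of
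$(\bP^1,\infty)$ is $W$ in degree zero. So the normalized \v{C}ech
nerve of $\pi$ yields the complex $R\Gamma(\Gamma,L)$, whose
cohomology is $k$ in every odd degree.

Finally, let $M$ be a model as in theorem \ref{thm:main} and put
$c_i=\dim_kH^i(R\Gamma(X,M)/p)$; these numbers vanish for large
$i$. If $Y\to X$ is tame and Galois with group $G$, proposition
\ref{prop:dual} shows that $H^\cdot_\rig(Y,\cE)$ is computed by a
bounded complex of finite projective $W[G]$-modules. In particular the
alternating trace of any element of order divisible by $p$ is zero. If
$G$ is a $p$-group the complex can be taken minimal, and it is then
free of rank $c_i$ in degree $i$. We obtain
\[
  \dim_KH^i_\rig(Y,\cE)\le c_i\,|G|,\qquad
  \chi(Y,\cE)=|G|\,\chi(X,\cE)
\]
for all such covers, with constants that depend only on $X$ and $\cE$.

\end{document}
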